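\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ls}{\lesssim}
\newcommand{\ve}{\varepsilon}

\begin{document}
\title[Large solutions of the Landau equation]{Global smooth solutions of the Landau equation and the Vlasov--Poisson--Landau system with large data via enhanced dissipation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the spatially inhomogeneous Landau equation with Coulomb potential on $\mathbb T^3\times\R^3$. We prove that every nonnegative Schwartz datum has a global smooth solution once the collision frequency is small enough. The datum need not be close to a Maxwellian, to vacuum, or to a homogeneous state. For the Vlasov--Poisson--Landau system we prove global regularity near any Landau damped Gevrey solution of the collisionless system which has positive density and whose final state stays Penrose stable while it relaxes. The neighbourhood does not depend on the collision frequency.
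\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
We are concerned with the Vlasov--Poisson--Landau (VPL) system
\begin{equation}\label{vpl}
\left\{\begin{aligned}
&\partial_tf+v\cdot\nabla_xf+\kappa E\cdot\nabla_vf=\nu Q(f,f),\qquad (x,v)\in\mathbb T^3\times\R^3,\\
&E=E[f]=\nabla_x\Delta_x^{-1}\Big(\rho[f]-\int_{\mathbb T^3}\rho[f]\,dx\Big),\qquad \rho[f]=\int_{\R^3}f\,dv,
\end{aligned}\right.
\end{equation}
with $f|_{t=0}=f_{\rm in}\ge0$. The torus $\mathbb T^3=(\R/2\pi\mathbb Z)^3$ carries the normalized measure. The constant $\nu>0$ is the collision frequency, or inverse Knudsen number, and $\kappa\in\R$ is the coupling constant, which is positive for a plasma. The Landau--Coulomb operator is
\[
Q(g,f)=\nabla_v\cdot\big(a[g]\nabla_vf-b[g]f\big),\qquad
a[g]=\frac{|v|^2I-v\otimes v}{|v|^3}*g,\qquad b[g]=-\frac{2v}{|v|^3}*g .
\]

For $\kappa=0$, \eqref{vpl} is the Landau equation. Guillen--Silvestre \cite{GS} proved that its $x$-independent solutions never blow up. For $x$-dependent data, global regularity in the large is a central open problem of kinetic theory. Villani \cite{V} constructed renormalized solutions with a defect measure, and Henderson--Snelson--Tarfulea \cite{HST} constructed local smooth solutions. Global smooth solutions near a Maxwellian were obtained by Guo \cite{G1}; see \cite{CM} for polynomial tails and \cite{G2} for the VPL system. For moderately soft potentials in the whole space, Luk \cite{L} treated data near vacuum. Recently, singularities were constructed for very hard potentials \cite{BCG}, and global smooth solutions were obtained for the Landau--Fermi--Dirac equation \cite{GH}. Neither result covers \eqref{vpl}.

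Many plasmas are weakly collisional: $\nu\ll1$. For $\nu=0$, Mouhot--Villani \cite{MV} proved Landau damping near any sufficiently regular Penrose stable homogeneous state; see \cite{BMM,GNR} for Gevrey classes of index $s<3$. For $0<\nu\ll1$, Chaturvedi--Luk--Nguyen \cite{CLN} treated Sobolev perturbations of a Maxwellian of size $\ve\nu^{1/3}$; see Zhao--Zi \cite{ZZ} on the sharpness of the threshold. Bedrossian--Zhao--Zi \cite{BZZ} treated Gevrey perturbations of a Maxwellian, of index $s<2$ and of size independent of $\nu$. In \cite{CLN,BZZ} the solution is close to thermal equilibrium from the start.

This leaves the following question: \emph{does a weakly collisional plasma which starts far from equilibrium stay smooth for all time and thermalize?} We approach it with an idea from chemotaxis. Following Kiselev--Xu \cite{KX}, Bedrossian--He \cite{BH} and Zeng--Zhang--Zi \cite{ZZZ}, Cui--Wang \cite{CW} showed that a strong Poiseuille flow prevents blow-up in a Keller--Segel--Navier--Stokes system for any mass. The non-zero modes undergo enhanced dissipation, which is captured by a resolvent estimate, and the zero mode solves a lower dimensional problem which is regular for large data. In the time variable $\tau=\nu t$, the transport term of \eqref{vpl} is a shear flow of amplitude $\nu^{-1}$ in phase space. The lower dimensional problem is
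\begin{equation}\label{hom}
\partial_\tau F=Q(F,F),\qquad F|_{\tau=0}=F_{\rm in}(v),
\end{equation}
which is regular by \cite{GS}.

Let $\cS$ be the Schwartz class on $\mathbb T^3\times\R^3$. Our first result concerns the Landau equation. The notation is collected at the end of this section.

\begin{theorem}\label{thm1}
Let $\kappa=0$ and $0\le f_{\rm in}\in\cS$, $f_{\rm in}\not\equiv0$. There is $\nu_0>0$, depending on $f_{\rm in}$, such that for $0<\nu\le\nu_0$ the equation \eqref{vpl} has a unique solution $0\le f\in C^\infty([0,\infty);\cS)$. It converges in $L^2$ to a Maxwellian as $t\to\infty$.
\end{theorem}

\begin{remark}
To our knowledge this is the first global regularity result for the inhomogeneous Landau--Coulomb equation on the torus with no condition on the size or shape of the datum. Vacuum regions are allowed. The number $\nu_0$ is not explicit, and the theorem does not settle regularity for all data at one fixed $\nu$.
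\end{remark}

When $\kappa\ne0$, free transport is replaced by a solution of the Vlasov--Poisson system. Put $\Gamma=(\nabla_x,\nabla_v+t\nabla_x)$, and fix $1\le s<3$ and $R\ge1$. We call a solution $f^*\ge0$ of \eqref{vpl} with $(\nu,\kappa)=(0,\kappa_*)$ \emph{damped} if, for all $n,m,\alpha$,
\begin{equation}\label{damped}
\sup_{t\ge0}\|f^*\|_{H^n_m}<\infty,\qquad
\sup_{t\ge0}\|\la v\ra^7\Gamma^\alpha f^*\|_{L^2}\le R^{|\alpha|+1}|\alpha|!^s,\qquad \inf_{t,x}\rho[f^*]>0 .
\end{equation}
No smallness is required. The field $E^*=E[f^*]$ decays faster than any power of $t$, so the $x$-average of $f^*(t)$ converges in $\cS$ to a limit $F_{\rm in}$. Let $F$ solve \eqref{hom}, and let $F(\infty)$ be its Maxwellian limit (Lemma \ref{l:hom}). We assume the Penrose condition along this trajectory:
\begin{equation}\label{P}
1+\kappa_*\int_0^\infty e^{-zt}\,t\,\widehat F(\tau,kt)\,dt\neq0
\qquad\text{for }{\rm Re}\,z\ge0,\ k\in\mathbb Z^3\setminus\{0\},\ \tau\in[0,\infty].
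\end{equation}

\begin{theorem}\label{thm2}
Let $f^*$ be damped, assume \eqref{P}, and let $r\ge4$ be an integer. Let $\mathcal B$ be a bounded subset of $\cS$ whose elements $g$ are nonnegative and satisfy
\begin{equation}\label{gev}
\|\la v\ra^7\partial_{x,v}^\alpha g\|_{L^2}\le R^{|\alpha|+1}|\alpha|!^s\quad\text{for all }\alpha .
\end{equation}
There are $\ve_0,C>0$ such that, if $f_{\rm in}\in\mathcal B$, $\nu>0$ and
\[
\ve:=\nu+|\kappa-\kappa_*|+\|f_{\rm in}-f^*(0)\|_{L^2}\le\ve_0,
\]
then \eqref{vpl} has a unique solution $0\le f\in C^\infty([0,\infty);\cS)$, and it converges in $L^2$ to a Maxwellian. Moreover, for all $t\ge0$,
\begin{equation}\label{rates}
\begin{gathered}
\|E(t)\|_{L^\infty}\le C\la t\ra^{-r},\qquad \|f_{\neq}(t)\|_{L^2}\le C\big(\la\nu t^3\ra^{-r}+\nu^r\big),\\
\|f_0(t)-F(\nu t)\|_{L^2}\le C\la t\ra^{-1}+o(1),
\end{gathered}
\end{equation}
where $o(1)\to0$ as $\ve\to0$, uniformly in $t$.
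\end{theorem}

The hypotheses can be verified in two large families of examples.

\begin{corollary}\label{cor}
Let $0<g\in\cS$ satisfy \eqref{gev}.
\begin{enumerate}
\item[(i)] If $\nu+|\kappa|$ is small enough, the solution of \eqref{vpl} with $f_{\rm in}=g$ is global, smooth, and converges to a Maxwellian. No relation between $\nu$ and $\kappa$ is needed.
\item[(ii)] If $g=g(|v|)$, then Theorem \ref{thm2} applies to $f^*=g$ for every $\kappa_*>0$.
\end{enumerate}
\end{corollary}

\begin{remark}
The VPL system with unit constants on a torus of side $2\pi L$ rescales to \eqref{vpl} with $\nu=L$ and $\kappa=L^2$. By {\rm(i)}, the datum $g(x/L,v)$ therefore has a global solution for small $L$. Part {\rm(ii)} extends the $\nu$-independent stability of \cite{BZZ}, with the weaker decay rates \eqref{rates}, from the Maxwellian to all positive radial Gevrey profiles.
\end{remark}

\begin{remark}
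Besides the scheme of \cite{CW}, we use several known ideas. Arkeryd--Esposito--Pulvirenti \cite{AEP} solved the Boltzmann equation for weakly inhomogeneous data by following a homogeneous solution until it is near equilibrium. The fields $\Gamma$ are used for the VPL system in \cite{CLN,BZZ}. The decreasing Gevrey radius, the Schur test for echoes and the resolvent kernel come from \cite{MV,BMM,GNR}.
\end{remark}

Section \ref{s:method} reduces the theorems to two propositions. Section \ref{s:ts} contains the linear time-space estimates and Section \ref{s:ap} the a priori estimates. The propositions and the corollary are proved in Section \ref{s:proof}.

\medskip\noindent\textbf{Notations}:
\begin{itemize}
\item $A\ls B$ means $A\le CB$, with $C$ independent of $\nu\le1$, of $\ve$ and of the time interval. The symbol $o(1)$ refers to $\ve\to0$ and is uniform in time.
\item $f_0=\int f\,dx$ and $f_{\neq}=f-f_0$ are the zero and non-zero modes. We write $\widehat f(k,\xi)=\iint e^{-ik\cdot x-i\xi\cdot v}f\,dxdv$, $\ \cD=\partial_t+v\cdot\nabla_x$, and $L_gu=Q(g,u)+Q(u,g)$.
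\item $H_m$ is the space with scalar product $\la f,h\ra_m=\iint\la v\ra^{2m}f\bar h\,dxdv$. The dissipation norm is
\[
\|f\|_{D_m}^2=\iint\la v\ra^{2m}\big(|\nabla_vf|_\sigma^2+\la v\ra^{-3}|f|^2\big)dxdv,\qquad |\xi|_\sigma^2=\la v\ra^{-3}\big(|\xi|^2+|v\times\xi|^2\big),
\]
and $D_m'$ is the dual norm with respect to $\la\cdot,\cdot\ra_m$.
\item $\|f\|_{H^n_m}^2=\sum_{|\alpha|\le n}\|\Gamma^\alpha f\|_{H_m}^2$, and likewise for $D^n_m$. For a field $E(t,x)$ with mean zero, $\|E\|_n=\sum_{|\alpha|\le n}\|\Gamma^\alpha E\|_{L^2_x}\approx\la t\ra^n\|\nabla_x^nE\|_{L^2_x}$.
\item On a given time interval we set
\[
\|f\|_{X^n_m}=\|f\|_{L^\infty H^n_m}+\nu^{\frac12}\|f\|_{L^2D^n_m},\qquad
\|G\|_{Y^n_m}=\nu^{-\frac12}\sum_{|\alpha|\le n}\|\Gamma^\alpha G\|_{L^2D'_m}.
\]
The index $n=0$ is omitted.
\end{itemize}

\section{Methodology}\label{s:method}
The fields $\Gamma$ commute with $\cD$, with $\nabla_v$ and with $f\mapsto E[f]$, and $\Gamma Q(g,h)=Q(\Gamma g,h)+Q(g,\Gamma h)$. We shall use the following elementary bounds without comment:
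\begin{gather*}
\|(f,\nabla_vf)\|_{H^n_{m-3/2}}\ls\|f\|_{D^n_m},\qquad
\|\nabla_vf\|_{H^n_m}+\|f\|_{D^n_m}\ls\la t\ra\|f\|_{H^{n+1}_m},\\
\|(G,\nabla_vG)\|_{D_m'}\ls\|G\|_{H_{m+3/2}},\qquad
\la t\ra^p\|E[f]\|_n\ls\|f_{\neq}\|_{H^{n+p}_2},\\
|\widehat f(k,\xi)|\ls\la k,\xi+kt\ra^{-n}\|f\|_{H^n_2}.
\end{gather*}
The $H^n_m$ norm is an ordinary weighted Sobolev norm of $f(t,x+tv,v)$, so interpolation inequalities hold uniformly in $t$. Products are estimated in $L^2_x$ by the H\"older and Sobolev inequalities, at the cost of two $x$-derivatives shared between the factors. If $\cD u=G$, then
\begin{equation}\label{duh}
\widehat u(t,k,0)=\widehat u(t',k,k(t-t'))+\int_{t'}^t\widehat G(t'',k,k(t-t''))\,dt''.
\end{equation}

With $\mathcal N=\nu Q(f_{\neq},f_{\neq})-\kappa E\cdot\nabla_vf_{\neq}$, the system splits into
\begin{align}
&\partial_tf_0=\nu Q(f_0,f_0)+\mathcal N_0,\label{zero}\\
&(\cD-\nu L_{f_0})f_{\neq}+\kappa E[f_{\neq}]\cdot\nabla_vf_0=\mathcal N_{\neq}.\label{nonzero}
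\end{align}

We prove both theorems together. By increasing $s$ we may assume $2<s<3$. For Theorem \ref{thm2}, put $t_0=0$. For Theorem \ref{thm1}, put $f^*=f_{\rm in}(x-tv,v)$, $\kappa_*=0$, $\ve=\nu$, $r=4$ and $s=5/2$; no Gevrey bound is used in this case. Since $\rho[f^*]$ converges uniformly to a positive constant, we can then fix $t_0$ so that $\rho_*:=\inf_{t\ge t_0,\,x}\rho[f^*]>0$. We use this notation in both cases, and set
\[
\delta=\frac{3-s}{20},\qquad t_1=\nu^{-1/(3-\delta)}.
\]
Thus $\nu t_1\to0$, while $\nu t_1^3$ is a negative power of $\nu$. By time $t_1$ the non-zero modes have dissipated, but collisions have hardly moved the zero mode.

\begin{proposition}\label{p1}
For small $\ve$ the solution exists on $[0,t_1]$. Given $n,m,p$, if $\ve$ is small enough, then on this interval
\[
\|f_{\neq}(t)\|_{H^n_m}\ls\la\nu t^3\ra^{-p},\qquad \|f_0(t)-F_{\rm in}\|_{H^n_m}\ls\la t\ra^{-1}+o(1).
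\]
\end{proposition}

\begin{proposition}\label{p2}
For small $\ve$ the solution is global and converges in $H_7$ to a Maxwellian. For $t\ge t_1$,
\[
\|f_{\neq}(t)\|_{H^r_7}\le\nu^r,\qquad \|f_0(t)-F(\nu t)\|_{H^r_7}=o(1).
\]
\end{proposition}

Since $\|E\|_{L^\infty}\ls\la t\ra^{-r}\|f_{\neq}\|_{H^r_2}$, these propositions imply Theorems \ref{thm1} and \ref{thm2}.

Proposition \ref{p1} rests on a bootstrap. Let $K\ge1$, $0<\lambda_0\le1/(2R)$, $N=\lceil\nu^{-2}\rceil$, and for $n\ge1$ define
\[
\lambda(t)=\lambda_0e^{-K\int_0^t(1+t')^{-1-\delta}dt'},\qquad c_n(t)=\frac{\lambda(t)^{n-1}}{n!^s},\qquad
\mu_n(t)=-\frac{c_n'}{c_n}=\frac{K(n-1)}{(1+t)^{1+\delta}}.
\]
Note that $\lambda$ is bounded below. Our energy functionals are
\begin{align*}
A_n&=\max_{|\alpha|=n}\Big(\|c_n\Gamma^\alpha f\|_{X^2_7}+\|\mu_n^{1/2}c_n\Gamma^\alpha f\|_{L^2H^2_7}\Big),& \mathbf A&=\max_{2\le n\le N}A_n,\\
e_n&=\max_{|\alpha|=n}\big\|\la t\ra\mu_n^{-1/2}c_n\|\Gamma^\alpha E\|_2\big\|_{L^2_t}\quad(n\ge2),& \mathbf e&=\max_{2\le n\le N}e_n .
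\end{align*}
The hypotheses, on an interval $[t_0,T]$ with $T\le t_1$, are
\begin{equation}\label{H}
\rho[f]\ge\rho_*/2,\qquad\|f\|_{X^4_7}\le2B,\qquad\text{and, for Theorem \ref{thm2} only, }\ \mathbf A\le2 .
\end{equation}
They imply $A_1\ls B$. The constants are chosen in the order $B$, $K$, $\lambda_0$, $\ve_0$.

\section{Time-space estimates}\label{s:ts}
\subsection{Statement of the estimates}
In this section functions are smooth in $t\in I=[T_0,T]$ with values in $\cS$. The first estimate allows large $x$-dependent coefficients on intervals of length at most $1/\nu$.

\begin{lemma}\label{l:short}
Let $n\ge0$, $m\ge5$, $\nu|I|\le1$ and $\mu=\mu(t)\ge0$. Assume that
\[
g\ge0,\qquad\rho[g]\ge\Lambda^{-1},\qquad\|g\|_{X^{n+2}_m}+\int_I\la t\ra\|\mathsf E\|_{n+2}\,dt\le\Lambda .
\]
If $(\cD+\mathsf E\cdot\nabla_v-\nu L_g+\mu)u=G+\mu^{1/2}G'$, then, with $C=C(n,m,\Lambda)$,
\[
\|u\|_{X^n_m}+\|\mu^{1/2}u\|_{L^2H^n_m}\le C\big(\|u(T_0)\|_{H^n_m}+\|G\|_{Y^n_m}+\|G'\|_{L^2H^n_m}\big).
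\]
The following variants also hold.
\begin{enumerate}
\item[(a)] If $L_g$ is replaced by $Q(g,\cdot)$, the norm of $g$ may be weakened to $X^{n+2}_5$.
\item[(b)] If $\mathsf E=0$, then $\Gamma$ may be replaced by $\Gamma-i\zeta$ in the norms of $u,G,G'$, uniformly in $\zeta\in\R^6$.
\end{enumerate}
\end{lemma}

The second estimate concerns non-zero modes and holds on intervals of any length.

\begin{lemma}\label{l:long}
Let $g=g(t,v)\ge0$ satisfy $\rho[g]\ge\Lambda^{-1}$ and $\|g\|_{L^\infty H^3_9}\le\Lambda$, and let $u=u_{\neq}$.
\begin{enumerate}
\item[(i)] If $\nu$ is small and $(\cD-\nu L_g)u=G$, then
\[
\|u\|_{X_7}+\nu^{1/6}\|u\|_{L^2H_0}\ls\|u(T_0)\|_{H_7}+\|G\|_{Y_7}.
\]
\item[(ii)] Assume \eqref{P}. There is $\ve_1>0$, depending on $\Lambda,\kappa_*,F$, with the following property. If $\nu+|\kappa-\kappa_*|+\sup_I\|g(t)-F(\nu t)\|_{H_2}\le\ve_1$ and $(\cD-\nu L_g)u+\kappa E[u]\cdot\nabla_vg=G$, then
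\[
\|u\|_{X_7}\ls\nu^{-1}\big(\|u(T_0)\|_{H_7}+\|G\|_{Y_7}\big).
\]
\end{enumerate}
\end{lemma}

\subsection{The collision operator}
Estimates of the following kind are known, cf.\ \cite{G1,CM}. We prove the form that we need.

\begin{lemma}\label{l:Q}
For functions of $v$ and $m\ge0$,
\begin{equation}\label{Q1}
\|Q(g,u)\|_{D_m'}\ls\|g\|_{H_5}\|u\|_{D_m}+|\rho[g]|\,\|u\|_{H_m}.
\end{equation}
If $g\ge0$, $\rho[g]\ge\Lambda^{-1}$, $\|g\|_{H_5}\le\Lambda$ and $m\ge5$, then, with $c,C>0$ depending on $m,\Lambda$,
\begin{equation}\label{Q2}
{\rm Re}\,\la Q(g,u),u\ra_m\le-c\|u\|_{D_m}^2+C\|u\|_{L^2(|v|\le C)}^2 .
\end{equation}
\end{lemma}
\begin{proof}
Put $z=v-v_*$. Treating $|v|\ge2|v_*|+1$ and its complement separately, we find
\[
\frac{|z\times\xi|^2}{|z|^3}\ls\la v_*\ra^3(1+|z|^{-1})|\xi|_\sigma^2,\qquad
\Big|\frac z{|z|^3}-\frac v{\la v\ra^3}\Big|\ls\frac{\la v_*\ra^3}{\la v\ra^3}(1+|z|^{-2}).
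\]
The Cauchy--Schwarz and Hardy--Littlewood--Sobolev inequalities then give
\[
|a[g]\xi\cdot\xi'|\ls\|g\|_{H_5}|\xi|_\sigma|\xi'|_\sigma,\qquad
b[g]=\la v\ra^{-3}\big(-2\rho[g]v+q\big),\qquad\|q\|_{L^\infty+L^6}\ls\|g\|_{H_5}.
\]
For real $u,h$ we have
\[
\la Q(g,u),h\ra_m=-\int\la v\ra^{2m}\big(a[g]\nabla u-b[g]u\big)\cdot\big(\nabla h+2m\la v\ra^{-2}vh\big)dv .
\]
Since $|\xi|\le\la v\ra^{3/2}|\xi|_\sigma$ and $\|\la v\ra^{m-3/2}u\|_{L^2\cap L^6}\ls\|u\|_{D_m}$, we obtain \eqref{Q1}.

Under the assumptions of \eqref{Q2}, a fixed ball carries $g$-mass at least $1/(2\Lambda)$. By the $L^2$ bound, its intersection with any cylinder of small fixed radius carries at most $1/(4\Lambda)$. Hence the integral of $|z\times\xi|^2g(v_*)$ over this ball is at least $c(|\xi|^2+|v\times\xi|^2)$, and $a[g]\xi\cdot\xi\ge c|\xi|_\sigma^2$. Using $\nabla\cdot b[g]=-8\pi g$, we compute
\[
\la Q(g,u),u\ra_m=\int\la v\ra^{2m}\Big(-a[g]\nabla u\cdot\nabla u-\frac{2mu}{\la v\ra^2}a[g]v\cdot\nabla u+\frac{m\,b[g]\cdot v}{\la v\ra^2}u^2+4\pi gu^2\Big)dv .
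\]
Set $\psi=\la v\ra^{m-2}u$. The second term is $O(\|u\|_{D_m}\|\psi\|_{L^2})$. The last two are at most
\[
-2m\rho[g]\|u\|_{H_{m-3/2}}^2+C\int(1+|q|+\la v\ra^4g)\psi^2dv\le-c\|u\|_{H_{m-3/2}}^2+C\|\psi\|_{L^2\cap L^4}^2 .
\]
Finally, $\|\psi\|_{L^2\cap L^4}\le\eta\|u\|_{D_m}+C_\eta\|u\|_{L^2(|v|\le C_\eta)}$ for every $\eta>0$.
\end{proof}

We record some consequences. Let $m\ge7$ and let $g=g(v)$ be bounded in $H^1_m$. Since $5<m-\frac32$, the term $Q(u,g)$ is of lower order. Therefore
\begin{align}
{\rm Re}\,\la L_gu,u\ra_m&\le-c\|u\|_{D_m}^2+C\|u\|^2_{L^2(|v|\le C)}&&\text{if $g$ is as in \eqref{Q2}},\label{L1}\\
\|L_gu\|_{D_m'}&\ls\|g\|_{H^1_m}\|u\|_{D_m}&&\text{if }\rho[g]=0.\label{L2}
\end{align}
For functions of $(x,v)$ and $n'=\max(n,2)$, \eqref{Q1} gives
\begin{equation}\label{Q3}
\sum_{|\alpha|\le n}\|\Gamma^\alpha Q(g,u)\|_{D_m'}\ls\|g\|_{H_5^{n'}}\big(\|u\|_{D^n_m}+\|u\|_{H^n_m}\big).
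\end{equation}
Next define
\[
\gamma_k[G]=\sup_\xi\la\xi\ra^{-2}\la k,\xi+kt\ra^2|\widehat G(k,\xi)|,\qquad[G]=\|\gamma_k[G]\|_{\ell^2_k}.
\]
We have $Q(g,u)=\nabla_v^2:(a[g]u)-2\nabla_v\cdot(b[g]u)$, and the kernels of $a$ and $b$ belong to $L^1+L^\infty$. Hence, by Minkowski's inequality and Plancherel's identity in $x$,
\begin{equation}\label{Q4}
\begin{gathered}
|\widehat{Q(g,u)}(k,\xi)|\ls\la\xi\ra^2\|g\|_{H_2}\|u\|_{H_2},\\
[Q(g,u)]\ls\|g\|_{H^2_2}\|u\|_{H^2_2},\qquad[\nabla_vG]\ls\|G\|_{H^2_2}.
\end{gathered}
\end{equation}

\subsection{Resolvent estimates}
The next lemma is the source of enhanced dissipation at large times. As in \cite{CW}, we divide by the shear profile outside a critical layer and interpolate inside it. The result is a hypoelliptic estimate of the type found in \cite{B}.

\begin{lemma}\label{l:res}
Let $|k|\ge1$, $\omega\in\R$ and $0<d\le1$. If $(k\cdot v-\omega)u=G_0+G_1$ in $\R^3$, then
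\[
\|u\|_{L^2}\ls d\|u\|_{W^{1,2}}+d^{-1}\|G_0\|_{L^2}+d^{-2}\|G_1\|_{W^{-1,2}}.
\]
\end{lemma}
\begin{proof}
Put $y=(k\cdot v-\omega)/|k|$ and test the equation against $y\bar u/(y^2+d^2)$. This gives
\[
\int\frac{y^2|u|^2}{y^2+d^2}\,dv\ls d^{-1}\|G_0\|_{L^2}\|u\|_{L^2}+d^{-2}\|G_1\|_{W^{-1,2}}\big(d\|u\|_{W^{1,2}}+\|u\|_{L^2}\big).
\]
The one-dimensional inequality $\|u\|_{L^\infty}^2\le\|u\|_{L^2}\|u'\|_{L^2}$ in the direction of $k$ gives
\[
\int\frac{d^2|u|^2}{y^2+d^2}\,dv\le\pi d\|u\|_{L^2}\|\nabla u\|_{L^2}.
\]
Add the two bounds and use Young's inequality.
\end{proof}

\begin{lemma}\label{l:vol}
Assume \eqref{P} and put $\cK^\tau_k(t)=\kappa_*t\widehat F(\tau,kt)$ for $t\ge0$. The Volterra equation $\phi+\cK_k^\tau*\phi=\psi$ has the solution $\phi=\psi-\mathcal R_k^\tau*\psi$, where $|\mathcal R^\tau_k(t)|\ls\la t\ra^{-2}$ uniformly in $k\ne0$ and $\tau\in[0,\infty]$.
\end{lemma}
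\begin{proof}
By Lemma \ref{l:hom} below, $F\in C([0,\infty];\cS)$. Let $\widetilde\cK$ be the Laplace transform of $\cK_k^\tau$. Direct integration and two integrations by parts give $|\partial_z^j\widetilde\cK|\ls(|k|^2+|z|^2)^{-1}$ for ${\rm Re}\,z\ge0$ and $j\le2$. By \eqref{P} and compactness, $|1+\widetilde\cK|\ge c>0$. Thus $\widetilde\cK/(1+\widetilde\cK)$ is holomorphic for ${\rm Re}\,z>0$, and it is $O(\la z\ra^{-2})$ with two derivatives. Its inverse Laplace transform is $\mathcal R_k^\tau$.
\end{proof}

\subsection{Proof of the time-space estimates}
\begin{proof}[Proof of Lemma \ref{l:short}]
Apply \eqref{Q2} at each $x$ to $Q(g,u)$, and \eqref{Q1} to $Q(u,g)$. We get
\begin{multline*}
\frac d{dt}\|u\|_{H_m}^2+\mu\|u\|_{H_m}^2+c\nu\|u\|_{D_m}^2\\
\le C\big(\nu+\nu\|g\|_{D^2_m}^2+\|\mathsf E\|_{L^\infty}\big)\|u\|_{H_m}^2+C\nu^{-1}\|G\|_{D_m'}^2+\|G'\|_{H_m}^2 .
\end{multline*}
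Gronwall's inequality proves the case $n=0$. For $1\le|\alpha|\le n$, the function $\Gamma^\alpha u$ solves the same equation with additional sources $\nu L_{\Gamma^\beta g}\Gamma^{\alpha-\beta}u$ and $\Gamma^\beta\mathsf E\cdot\nabla_v\Gamma^{\alpha-\beta}u$, where $\beta\ne0$. Put $\Gamma^\beta g$ and $\Gamma^\beta\mathsf E$ in $L^\infty_x$. By \eqref{Q1}, the sources of the first kind are $O(\|u\|_{X^{n-1}_m})$ in $Y_m$. Those of the second kind are $O(\la t\ra\|\mathsf E\|_{n+2}\|u\|_{H^n_m})$ in $H_m$. Induction and Gronwall's inequality finish the proof.

Only the terms $Q(\cdot,\Gamma^\beta g)$ used the weight $m$ on $g$, which gives (a). For (b), the same proof applies because $(\Gamma-i\zeta)L_gu=L_g(\Gamma-i\zeta)u+L_{\Gamma g}u$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:long}]
(i) By \eqref{L1},
\begin{equation}\label{en}
\|u\|_{X_7}\ls\|u(T_0)\|_{H_7}+\|G\|_{Y_7}+\nu^{1/2}\|u\|_{L^2H_0}.
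\end{equation}
Let $\chi(t)=\min\{1,\nu^{1/3}{\rm dist}(t,\R\setminus I)\}$. Then $\cD(\chi u)=\chi'u+\chi(\nu L_gu+G)$. By \eqref{Q1} with $m=0$,
\[
\|\nu L_gu+G\|_{L^2_{t,x}W_v^{-1,2}}\ls\nu^{1/2}\big(\|u\|_{X_7}+\|G\|_{Y_7}\big).
\]
Also $\nu^{-1/3}\|\chi'u\|_{L^2H_0}+\|(1-\chi)u\|_{L^2H_0}\ls\nu^{-1/6}\|u\|_{X_7}$. Take the Fourier transform in $(t,x)$ and apply Lemma \ref{l:res} with $d=\nu^{1/3}$. This yields
\[
\nu^{1/6}\|u\|_{L^2H_0}\ls\|u\|_{X_7}+\|G\|_{Y_7}.
\]
For small $\nu$ the last term of \eqref{en} is absorbed, and (i) follows.

(ii) Let $u^\circ$ solve the problem of (i) with the same datum and source. Let $\phi_{k,t'}$ solve $(\cD-\nu L_g)\phi=0$ with $\phi(t')=e^{ik\cdot x}\nabla_vg(t')$. The densities $\rho_k=\widehat u(\cdot,k,0)$ and $\rho_k^\circ=\widehat{u^\circ}(\cdot,k,0)$ satisfy
\[
\rho_k(t)+\int_{T_0}^t\cK_k(t,t')\rho_k(t')\,dt'=\rho_k^\circ(t),\qquad
\cK_k(t,t')=-\frac{i\kappa k}{|k|^2}\cdot\widehat\phi_{k,t'}(t,k,0).
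\]
Take $\zeta=(k,kt')$. By (i), \eqref{L2} and induction, $\|(\Gamma-i\zeta)^\alpha\phi_{k,t'}\|_{X_7}\ls1$ for $|\alpha|\le2$. Together with \eqref{duh} and \eqref{Q4}, this gives
\begin{gather*}
|\cK_k(t,t')|+|\cK_k^\tau(t-t')|\ls|k|^{-1}\la t-t'\ra^{-2},\\
\big|\cK_k(t,t')-\kappa(t-t')\widehat g(t',k(t-t'))\big|\ls\nu|k|\la t-t'\ra^3 .
\end{gather*}
Use the first bound for $|k|\ge\nu^{-1/2}$ and the second for the other $k$. Since $F$ is Lipschitz in $\tau$ with values in $L^1$, we obtain, for $t'\le t''\le t$,
\[
|\cK_k(t'',t')-\cK_k^{\nu t}(t''-t')|\ls\min\big\{\ve_1^{1/2}\la t-t'\ra^3,\ \la t''-t'\ra^{-2}\big\}.
\]
Now fix $t$. Write the equation for $\rho_k$ on $[T_0,t]$ as a perturbation of the equation with the frozen kernel $\cK_k^{\nu t}$, apply Lemma \ref{l:vol}, and evaluate at $t$. We find
\[
|\rho_k|\ls|\rho_k^\circ|+\la\cdot\ra^{-2}*|\rho_k^\circ|+\min\big\{\ve_1^{1/2}\la\cdot\ra^3,\la\cdot\ra^{-2}\big\}*|\rho_k| .
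\]
The last kernel tends to zero in $L^1$ as $\ve_1\to0$. So for small $\ve_1$,
\[
\|E[u]\|_{L^2_{t,x}}\ls\|\rho[u^\circ]\|_{L^2_{t,x}}\ls\nu^{-1/2}\|u^\circ\|_{X_7}.
\]
Hence $\|E[u]\cdot\nabla_vg\|_{Y_7}\ls\nu^{-1}\|u^\circ\|_{X_7}$, and (i) completes the proof.
\end{proof}

\section{A priori estimates}\label{s:ap}
\subsection{Local estimates}
The local theory is standard, cf.\ \cite{HST}.

\begin{lemma}\label{l:loc}
For $0\le f_{\rm in}\in\cS$, \eqref{vpl} has a unique maximal solution $0\le f\in C^\infty([0,T^*);\cS)$. If $T^*<\infty$, then $\|f\|_{H^4_5}$ is unbounded. If $\kappa=0$ and $t_0$ is given, then $T^*>t_0$ for small $\nu$, and each norm $\|f\|_{H^n_m}$ is bounded on $[0,t_0]$ uniformly in $\nu$.
\end{lemma}
\begin{proof}
For $g\ge0$, consider
\[
\cD u+\kappa E[g]\cdot\nabla_vu=\nu Q(g,u)=\nu\big(a[g]:\nabla_v^2u+8\pi gu\big).
\]
We claim that, for $n\ge4$ and $n'=\max(4,n-1)$,
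\begin{equation}\label{tame}
\frac d{dt}\|u\|_{H^n_m}\ls(\nu+|\kappa|)\la t\ra^2\big(\|g\|_{H^{n'}_5}\|u\|_{H^n_m}+\|g\|_{H^n_5}\|u\|_{H^{n'}_m}\big).
\end{equation}
Apply $\Gamma^\alpha$ and test against $W\Gamma^\alpha u$, where $W=\la v\ra^{2m}$. Recall that $\|a[g]\|_{L^\infty_v}\ls\|\la v\ra^5g\|_{L^2_v}$. If no derivative falls on $a[g]$, integrate by parts twice and use $a[g]\ge0$. If exactly one derivative $\Gamma_l$ falls on it, put $\mathsf a=Wa[\Gamma_lg]$, write $\Gamma^\alpha u=\Gamma_lh$, and use
\[
\iint(\mathsf a:\nabla_v^2h)\Gamma_lh=\iint\Big(\tfrac12(\Gamma_l\mathsf a)\nabla_vh\cdot\nabla_vh-(\nabla_v\cdot\mathsf a)\cdot\nabla_vh\,\Gamma_lh\Big).
\]
The term $E[g]\cdot\nabla_v\Gamma^\alpha u$ is integrated by parts once. The other terms lose no derivative and are bounded by Sobolev's inequality, in $x$ for the coefficients $a$ and $E$, and in $(x,v)$ for $gu$. This proves \eqref{tame}.

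The linear problem is solved by adding a small multiple of $\Delta_{x,v}$, and it preserves nonnegativity. By \eqref{tame}, the iterates of $g\mapsto u$ are bounded in every $H^n_m$ on an interval determined by the $H^4_5$ norm. They converge in $H_5$, by the same energy estimate and the bound $\|Q(g,u)\|_{H_5}\ls\la t\ra^2\|g\|_{H_5}\|u\|_{H^4_5}$. This also gives uniqueness. The remaining assertions follow from \eqref{tame} with $g=u=f$, by induction on $n$.
\end{proof}

The same argument solves all the auxiliary linear problems in this paper.

\subsection{Zero mode estimates}
We use three known facts.
\begin{enumerate}
\item[(F1)] The Fisher information $\int|\nabla F|^2/F\,dv$ of a nonnegative Schwartz solution of \eqref{hom} is finite and nonincreasing \cite[Theorem 1.1 and Section 2]{GS}.
\item[(F2)] If $F_{\rm in}\ge0$ has finite entropy and moments of all orders, then each moment of a solution of \eqref{hom} grows at most linearly. For a global solution, $\|F(\tau)-M\|_{L^1}\le C_p\la\tau\ra^{-p}$ for all $p$, where $M$ is the Maxwellian with the same mass, momentum and energy \cite[Theorem 2 and the moment estimates there]{CDH}.
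\item[(F3)] For a Maxwellian $M$, the operator $L_M$ is self-adjoint in $L^2(M^{-1}dv)$ with kernel ${\rm span}\{M,vM,|v|^2M\}$. If $\Pi$ is the orthogonal projection on the kernel, then $-\int wL_Mw\,M^{-1}\ge c\int\la v\ra^{-1}|w-\Pi w|^2M^{-1}$ \cite{G1}.
\end{enumerate}

\begin{lemma}\label{l:hom}
For $0\le F_{\rm in}\in\cS$, $F_{\rm in}\not\equiv0$, the solution of \eqref{hom} is global, bounded in $\cS$, and converges in $\cS$ to a Maxwellian.
\end{lemma}
\begin{proof}
By (F1) and Sobolev's inequality, $F$ is bounded in $L^3$. We have $\|w\|_{H_m}\le\|w\|_{L^3}^{3/4}\|\la v\ra^{4m}w\|_{L^1}^{1/4}$. Apply this to $F$ if the lifespan is finite, and to $F-M$ if it is infinite. In both cases (F2) shows that every $\|F\|_{H_m}$ is bounded on the whole lifespan. Since $\rho[\partial_v^\beta F]=0$ for $\beta\ne0$, Lemma \ref{l:Q} gives
\[
\frac d{d\tau}\|F\|_{H^n_m}^2+c\|F\|_{D^n_m}^2\le C\big(1+\|F\|_{D^{n-1}_m}^2\big)\|F\|_{H^n_m}^2,
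\]
where the $D^{n-1}_m$ term is absent for $n=0$. For $n\ge1$ we also have $\|F\|_{H^n_m}\ls\|F\|_{D^{n-1}_{m+2}}$. By induction and the uniform Gronwall lemma, $\|F\|_{H^n_m}$ and the integrals of $\|F\|_{D^n_m}^2$ over unit intervals are bounded. Lemma \ref{l:loc} shows that $F$ is global, and interpolation gives the convergence.
\end{proof}

For $(\theta,\theta',v_0)$ near $(1,1,0)$, the function
\begin{equation}\label{tilde}
\widetilde F(\tau,v)=\theta F(\theta\tau,\theta'v+v_0)
\end{equation}
also solves the homogeneous equation. It tends to $F$ in $C([0,\infty];\cS)$ as $(\theta,\theta',v_0)\to(1,1,0)$. Put $\mathsf m[w]=\int(1,v,|v|^2)w\,dv$.

\begin{lemma}\label{l:zero}
If $w=w(t,v)$ solves $\partial_tw=\nu L_{\widetilde F(\nu t)}w+G$ on $[T_0,T]$, then, uniformly in the parameters,
\[
\|w\|_{X_7}\ls\|w(T_0)\|_{H_7}+\|G\|_{Y_7}+\nu^{1/2}\|\mathsf m[w]\|_{L^2_t}.
\]
\end{lemma}
\begin{proof}
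Rescale time so that $\nu=1$, and let $M=\widetilde F(\infty)$. Up to any fixed time, the estimate follows from \eqref{L1} and Gronwall's inequality. After a large fixed time, $L_{\widetilde F-M}:D_7\to D_7'$ has small norm by \eqref{L2}. So it suffices to treat $L_M$.

We use a splitting as in \cite{C,CM}. By \eqref{L1}, there is $\chi\in C_c^\infty(\R^3)$ with $\la(L_M-\chi)u,u\ra_7\le-c\|u\|_{D_7}^2$. Write $w=w_1+w_2$, where
\[
\partial_tw_1=(L_M-\chi)w_1+G,\qquad\partial_tw_2=L_Mw_2+\chi w_1,\qquad w_2(T_0)=0 .
\]
Then $\|w_1\|_{X_7}\ls\|w(T_0)\|_{H_7}+\|G\|_{Y_7}$. The energy estimate for $w_2-\Pi w_2$ in $L^2(M^{-1}dv)$ and (F3) give $\|w_2-\Pi w_2\|_{L^2H_0}\ls\|w_1\|_{L^2H_0}$. Moreover, $\|\Pi w_2\|_{H_0}\ls|\mathsf m[w]|+\|w_1\|_{D_7}$. This bounds $\|w\|_{L^2H_0}$, and \eqref{L1} then bounds $\|w\|_{X_7}$.
\end{proof}

\subsection{Sobolev estimates}
\begin{lemma}\label{l:sob}
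Assume \eqref{H}. For fixed $n,m,p$ and small $\ve$, we have on $[0,T]$
\begin{equation}\label{sob}
\|f\|_{X^n_m}\ls1,\qquad\la t\ra^p\|E-E^*\|_n=o(1),\qquad\|f_0(t)-F_{\rm in}\|_{H^n_m}\ls\la t\ra^{-1}+o(1).
\end{equation}
One can choose $B$, independently of $K$ and $\lambda_0$, so that $\rho[f]\ge\frac34\rho_*$ and $\|f\|_{X^4_7}\le B$ on $[t_0,T]$ for small $\ve$.
\end{lemma}
\begin{proof}
On $[0,t_0]$ the first bound comes from Lemma \ref{l:loc}. On $[t_0,T]$, take first $m=7$. For Theorem \ref{thm2} the bound follows from \eqref{H}. For Theorem \ref{thm1} we have
\[
(\cD-\nu L_f)\Gamma^\alpha f=\nu\sum_{0<\beta<\alpha}\binom\alpha\beta Q(\Gamma^\beta f,\Gamma^{\alpha-\beta}f),\qquad\alpha\ne0,
\]
so Lemma \ref{l:short} and \eqref{Q3} bound $\|\Gamma^\alpha f\|_{X^2_7}$ by induction on $|\alpha|$. In both cases it follows that $\|E\|_n\ls\la t\ra^{-p}$. Lemma \ref{l:short}(a) then gives all weights $m$.

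Next,
\[
(\cD+\kappa E\cdot\nabla_v)(f-f^*)=(\kappa_*E^*-\kappa E)\cdot\nabla_vf^*+\nu Q(f,f).
\]
By Gronwall's inequality in $H_2$ and interpolation, $\|f-f^*\|_{H^n_m}=o(1)$ on each fixed bounded time interval. Since $E$ and $E^*$ decay faster than any power, the second bound follows.

For the third bound, use $\partial_tf_0=-\kappa(E\cdot\nabla_vf)_0+\nu Q(f,f)_0$. The first term is $O(\la t\ra^{-2})$ in $H^n_m$, and the same holds for $f^*$. In the double divergence form of $Q(f,f)_0$, the derivatives $\nabla_v$ may be replaced by $\nabla_v+t\nabla_x$. Hence the second term is $O(\nu)$ in $H^n_m$. Since $\nu t_1=o(1)$, we get $\|f_0-f_0^*\|_{H^n_m}=o(1)$ on $[0,T]$, which proves \eqref{sob}. In particular $\rho[f]=\rho[f_0]+\nabla\cdot E=\rho[f^*]+o(1)$.

Finally, write
\[
(\cD+\kappa E\cdot\nabla_v)f-\nu Q(F_{\rm in},f)=\nu Q(f-F_{\rm in},f).
\]
The Fourier multipliers of $a$ and $b$ are $O(|\xi|^{-2})$ and $O(|\xi|^{-1})$, and
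\[
\sum_{k\ne0}\int\big(|\xi|^{-2}+|\xi|^{-1}\big)\la k,\xi+kt\ra^{-8}d\xi\ls\la t\ra^{-1}.
\]
So \eqref{sob} shows that $a[\Gamma^\beta(f-F_{\rm in})]$ and $b[\Gamma^\beta(f-F_{\rm in})]$ are $O(\la t\ra^{-1})+o(1)$ in $L^\infty$ for $|\beta|\le4$. As $\|f\|_{D^4_{10}}\ls\la t\ra$, we obtain
\[
\|\nu Q(f-F_{\rm in},f)\|_{Y^4_7}^2\ls\nu\int_0^T\big(\la t\ra^{-2}+o(1)\big)\|f\|_{D^4_{10}}^2dt\ls\nu t_1+o(1)=o(1).
\]
Apply Lemma \ref{l:short}(a) with $g=F_{\rm in}$. By the second bound of \eqref{sob}, its constant depends only on $f^*$ and $\kappa_*$ once $\ve$ is small. Also $\|f(t_0)\|_{H^4_7}=\|f^*(t_0)\|_{H^4_7}+o(1)$. This determines $B$.
\end{proof}

\subsection{Field estimates}
This subsection is needed only for Theorem \ref{thm2}. We use
\begin{equation}\label{comb}
\sum_{|\beta|=j}\binom\alpha\beta=\binom nj,\qquad
\binom nj\frac{c_n}{c_jc_{n-j}}=\lambda\binom nj^{1-s},\qquad\sum_{0<j<n}\binom nj^{1-s}\ls n^{1-s},
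\end{equation}
where $|\alpha|=n$. The solution is not small. The small parameter in the next lemma is the inverse of the number of derivatives.

\begin{lemma}\label{l:field}
Assume \eqref{H}. There are $n_1$ and $C$ such that, uniformly in $n_1\le n\le N$,
\[
e_n\le\big(Cn^{-\delta}+o(1)\big)(1+\mathbf e).
\]
\end{lemma}
\begin{proof}
Constants may depend on $B,K,\lambda_0$, but not on $n$, which is large. Fix $|\alpha|=n$ and put
\[
\ell(t)=1/\mu_n(t),\qquad w(t,k)=\la t\ra^3|k|^2\ell(t)^{1/2}c_n(t).
\]
We must bound $w\,\widehat{\Gamma^\alpha E}$ in $L^2_t\ell^2_k$.

\smallskip\noindent\textbf{Step 1. Two easy regions.}
The times $t\le n^{1/3}$ contribute at most
\begin{equation}\label{early}
CA_n\sup_{t\le n^{1/3}}\la t\ra\ell(t)\ls n^{-1/4}.
\end{equation}
This settles $n=N$, because $N^{1/3}\ge t_1$. Let $n<N$. Since $c_n\ls n^sc_{n+1}$, the region $|k|\la t\ra>n^{s+\delta}$ contributes $O(n^{-\delta}e_{n+1})$. There remains
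\[
\Omega=\{(t,k):\ 0\le t\le T,\ k\ne0,\ |k|\la t\ra\le n^{s+\delta}\}.
\]
For a field $\mathsf E$, let $\|\mathsf E\|_\Omega=\|w\widehat{\mathsf E}\|_{L^2(\Omega)}$. From now on, times satisfy $\la t\ra\le n^{s+\delta}\le n^3$.

\smallskip\noindent\textbf{Step 2. The gain in $\Omega$.}
We have $\ell\ls\la t\ra n^{3\delta-1}\le n^{s-1+4\delta}$. Since $t\le t_1$, we also have $\nu\la t\ra^3\ls\la t\ra^\delta\le n^{3\delta}$. As $s=3-20\delta$, it follows that in $\Omega$
\begin{equation}\label{Theta}
\Theta:=\frac{\ell\la k\ell\ra^2}{|k|\la t\ra^2}\le\frac\ell{\la t\ra}+|k|\la t\ra\Big(\frac\ell{\la t\ra}\Big)^3\ls n^{-10\delta}.
\end{equation}
For $t'\le t$ put $\mathsf d=c_n(t)/c_n(t')=\exp(-\int_{t'}^t\mu_n)$. The function $\mu_n$ decreases, and $(1+t)\mu_n\gtrsim n^{1-3\delta}$. Hence, for fixed $p$ and large $n$,
\begin{equation}\label{dd}
\Big(\frac{\la t\ra}{\la t'\ra}\Big)^p\Big\la\frac{t-t'}{\ell(t)}\Big\ra^p\mathsf d\ls\mathsf d^{1/2}.
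\end{equation}
In particular, $w(t,k)\ls w(t',k)$.

Let $\mathcal TG=E[u]$, where $\cD u=G$ and $u(0)=0$. By \eqref{duh} and \eqref{dd},
\begin{align*}
w|\widehat{\mathcal TG}|(t,k)&\le\frac{\la t\ra\ell^{1/2}}{|k|}\int_0^t\mathsf d\,\la k(t-t')\ra^2\big(c_n\gamma_k[G]\big)(t')\,dt'\\
&\ls\Theta\int_0^t\mu_n(t)\,\mathsf d^{1/2}\,\big(\la\cdot\ra^3\ell^{1/2}c_n\gamma_k[G]\big)(t')\,dt'.
\end{align*}
The kernel $\mu_n(t)\mathsf d^{1/2}$ has integral at most $2$ in each variable. Schur's test gives
\begin{equation}\label{TG}
\|\mathcal TG\|_\Omega\ls n^{-10\delta}\big\|\la t\ra^3\ell^{1/2}c_n[G]\big\|_{L^2_t}.
\end{equation}
Since $\nu\la t\ra^3\ell^{1/2}\ls n^{s-1+7\delta}\mu_n^{1/2}$, we deduce from \eqref{Q4} that
\begin{equation}\label{TQ}
\|\nu\mathcal TQ(g,h)\|_\Omega\ls n^{s-1-3\delta}\big\|\mu_n^{1/2}c_n\|g\|_{H^2_2}\|h\|_{H^2_2}\big\|_{L^2_t}.
\end{equation}

\smallskip\noindent\textbf{Step 3. Lower order terms.}
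Write $\Gamma^\alpha f=u_1+u_2+u_3$, where $(\cD-\nu L_f)u_i=G_i$, $u_1(0)=u_3(0)=0$, and
\[
G_1+G_2=-\kappa\sum_{\beta\le\alpha}\binom\alpha\beta\Gamma^{\alpha-\beta}E\cdot\nabla_v\Gamma^\beta f,\qquad
G_3=\nu\sum_{0<\beta<\alpha}\binom\alpha\beta Q(\Gamma^\beta f,\Gamma^{\alpha-\beta}f).
\]
Here $G_1$ collects the terms with $|\beta|\le18$.

By \eqref{Q3}, \eqref{comb} and \eqref{H}, $\|c_nG_3\|_{Y^2_7}\ls n^{1-s}$. Lemma \ref{l:short} with $\mu=\mu_n$ gives $\|\mu_n^{1/2}c_nu_3\|_{L^2H^2_7}\ls n^{1-s}$. Now apply \eqref{TQ} to $E[u_3]=\mathcal T(\nu L_fu_3+G_3)$. In each term of $G_3$, one factor has order $j\ge n/2$, and $\mu_n\ls\mu_j$. Using \eqref{comb} again, we obtain
\[
\|E[u_3]\|_\Omega\ls n^{-3\delta}.
\]

Next, $G_2=\nabla_v\cdot\widetilde G$ with $c_n\|\widetilde G\|_{H^2_7}\ls\la t\ra^{-6}$. Indeed, the terms with $|\alpha-\beta|\le18$ obey this bound by the decay of $E$. By \eqref{comb}, the others sum to at most
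\[
C\sum_{18<j<n-18}\binom nj^{1-s}\ls n^{-18}\le\la t\ra^{-6}.
\]
Apply Lemma \ref{l:short} to $(1+t)^5c_nu_2$, with $m=5$ and $\mu=\mu_n-5/(1+t)\ge0$. It gives $c_n\|u_2\|_{H^2_5}\ls\nu^{-1/2}\la t\ra^{-5}$. By \eqref{Q4}, $c_n[\nu L_fu_2+G_2]\ls\la t\ra^{-5}$, which we insert in \eqref{TG}. The free transport of $u_2(0)$ contributes at most $C\|\la t\ra\ell^{1/2}c_n(t)/c_n(0)\|_{L^2_t}$, which is $O(n^{-1/2})$ by \eqref{dd}. Hence
\[
\|E[u_2]\|_\Omega\ls n^{-10\delta}.
\]

\smallskip\noindent\textbf{Step 4. Echoes.}
Let $|\beta|\le18$ and $g=\Gamma^\beta f$. Let $\phi=\phi_{\beta,k',t'}$ solve $(\cD-\nu L_f)\phi=0$ with $\phi(t')=e^{ik'\cdot x}\nabla_vg(t')$. By superposition,
\begin{equation}\label{u1}
\widehat{E[u_1]}(t,k)=\frac{i\kappa k}{|k|^2}\sum_{|\beta|\le18}\binom\alpha\beta\sum_{k'\ne0}\int_0^t\widehat{\Gamma^{\alpha-\beta}E}(t',k')\cdot\widehat\phi(t,k,0)\,dt'.
\end{equation}
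The inputs satisfy $\binom\alpha\beta\|w\,\widehat{\Gamma^{\alpha-\beta}E}\|_{L^2_t\ell^2_k}\ls n^{(1-s)|\beta|}\mathbf e$. By \eqref{duh},
\begin{equation}\label{phi}
\widehat\phi(t,k,0)=ik(t-t')\,\widehat g(t',k-k',k(t-t'))+\nu\int_{t'}^t\widehat{L_f\phi}(t'',k,k(t-t''))\,dt''.
\end{equation}
Put $\zeta=(k',k't')$ and $Z=\la k-k',kt-k't'\ra$. At time $t'$ we have $(\Gamma-i\zeta)^{\beta'}\phi=e^{ik'\cdot x}\nabla_v\Gamma^{\beta'}g$. By \eqref{sob} and Lemma \ref{l:short}(b), $\|(\Gamma-i\zeta)^{\beta'}\phi\|_{L^\infty H_5}\ls\la t'\ra$ for $|\beta'|\le8$. At the frequencies in the integral in \eqref{phi}, the symbol of $\Gamma-i\zeta$ is $i(k-k',kt-k't')$. So by \eqref{Q4} and the Leibniz rule, the second term of \eqref{phi} is at most
\[
C\nu\la t\ra(t-t')\la k(t-t')\ra^2Z^{-8}.
\]
If $k'\ne k$, then $t'\le|kt-k't'|+|k|(t-t')$, and so $\la t\ra\ls Z\la k(t-t')\ra$. In this case the first term of \eqref{phi} is at most
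\[
C|k|(t-t')Z^{-10}\ls|k|\la t\ra^{-2}(t-t')\la k(t-t')\ra^2Z^{-8}.
\]
Multiply these two bounds by $|k|^{-1}w(t,k)/w(t',k')\ls|k|^{-1}(\la t\ra/\la t'\ra)^4Z^2\mathsf d$. By \eqref{dd} and \eqref{Theta}, for $(t,k)\in\Omega$ the resulting kernels are at most
\[
C\big(1+\nu\la t\ra^3\big)\Theta\,|k|Z^{-6}\ls n^{-7\delta}|k|Z^{-6}.
\]
Moreover,
\[
\sum_{k'\neq0}\int|k|Z^{-6}dt'\ls\sum_{k'\neq0}\frac{|k|}{|k'|}\la k-k'\ra^{-5}\ls1,\qquad\sum_{k\ne0}\int|k|Z^{-6}dt\ls1 .
\]
By Schur's test, these terms contribute $O(n^{-7\delta}\mathbf e)$ to $\|E[u_1]\|_\Omega$.

\smallskip\noindent\textbf{Step 5. The linear response.}
Only the first term of \eqref{phi} with $k'=k$ is left. As $\widehat E(t',k)$ is parallel to $k$, its contribution to \eqref{u1} is
\[
-\kappa\sum_{|\beta|\le18}\binom\alpha\beta\int_0^t(t-t')\,\widehat{\Gamma^\beta f_0}(t',k(t-t'))\,\widehat{\Gamma^{\alpha-\beta}E}(t',k)\,dt'.
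\]
The kernels here are $O(\la t-t'\ra^{-2})$, and $w(t,k)\ls w(t',k)$. So the terms with $\beta\ne0$ contribute $O(n^{1-s}\mathbf e)$. By \eqref{sob}, the kernel for $\beta=0$, including the factor $\kappa$, differs from $\cK^0_k(t-t')$ by at most $(C\la t'\ra^{-1}+o(1))\la t-t'\ra^{-2}$. Split the integral at $t'=n^{1/3}$ and use \eqref{early}. The difference then contributes at most $Cn^{-1/4}+(Cn^{-1/3}+o(1))\mathbf e$. Altogether,
\[
\big\|w\big(\widehat{\Gamma^\alpha E}+\cK_k^0*\widehat{\Gamma^\alpha E}\big)\big\|_{L^2(\Omega)}\le\big(Cn^{-\delta}+o(1)\big)(1+\mathbf e).
\]
If $(t,k)\in\Omega$ and $t'\le t$, then $(t',k)\in\Omega$ and $w(t,k)\ls w(t',k)$. Lemma \ref{l:vol} therefore gives the same bound for $\|\Gamma^\alpha E\|_\Omega$.
\end{proof}

\section{Proof of Propositions \ref{p1} and \ref{p2}}\label{s:proof}
\begin{proof}[Proof of Proposition \ref{p1}]
\textbf{Step 1. Closing the bootstrap.}
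Lemma \ref{l:sob} improves the first two hypotheses in \eqref{H}. We now improve the third. Let $C_0$ denote constants that may depend on $B$, but not on $K$, $\lambda_0$ or $n$. For $|\alpha|=n\in[2,N]$,
\begin{multline*}
(\cD+\kappa E\cdot\nabla_v-\nu L_f+\mu_n)(c_n\Gamma^\alpha f)\\
=\nu c_n\sum_{0<\beta<\alpha}\binom\alpha\beta Q(\Gamma^\beta f,\Gamma^{\alpha-\beta}f)-\kappa c_n\sum_{0<\beta\le\alpha}\binom\alpha\beta\Gamma^\beta E\cdot\nabla_v\Gamma^{\alpha-\beta}f .
\end{multline*}
For small $\ve$, \eqref{sob} gives $\|E\|_4\le C_0\la t\ra^{-3}$. We apply Lemma \ref{l:short} in $X^2_7$, taking the first sum as $G$ and the second as $\mu_n^{1/2}G'$.

The datum is at most $C_0\lambda_0$, by \eqref{gev} and $\lambda_0R\le\frac12$. So is $\|G\|_{Y^2_7}$, by \eqref{Q3} and \eqref{comb}. In $\|G'\|_{L^2H^2_7}$, the terms with $|\beta|=1$ contribute at most
\[
C_0A_n\sup_t\frac{n\la t\ra\|E\|_3}{\mu_n}\le\frac{C_0}K .
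\]
Since $\mu_n\ge\mu_j$ for $j\le n$ and $s>2$, the other terms contribute at most
\[
C_0\sum_{j=2}^n\binom nj^{1-s}(n-j+1)^se_jA_{n-j+1}\le C_0\mathbf e .
\]
Thus
\begin{equation}\label{A}
\mathbf A\le C_0\big(\lambda_0+K^{-1}+\mathbf e\big).
\end{equation}

By \eqref{damped}, $\|\Gamma^\alpha E^*\|_2\le C_0\la t\ra^{-3}R^{n+6}(n+5)!^s$. So the quantity $e_n$ formed with $E^*$ is at most $C_0\lambda_0$ for every $n\ge2$. Choose $n_0\ge n_1$ so that $Cn_0^{-\delta}\le\lambda_0/2$ in Lemma \ref{l:field}. For $n<n_0$, \eqref{sob} gives $e_n\le C_0\lambda_0+o(1)$. For $n\ge n_0$ and small $\ve$, Lemma \ref{l:field} gives $e_n\le\lambda_0(1+\mathbf e)$. Since $\mathbf e$ is finite and $\lambda_0\le\frac12$, we conclude that $\mathbf e\le C_0\lambda_0$.

Taking $K$ large, $\lambda_0$ small and then $\ve$ small, we get $\mathbf A\le1$ from \eqref{A}. The hypotheses \eqref{H} hold strictly at $T=t_0$, and the quantities in them are continuous in $T$. By Lemma \ref{l:loc}, the solution exists and satisfies \eqref{H} and \eqref{sob} up to $T=t_1$.

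\smallskip\noindent\textbf{Step 2. Enhanced dissipation.}
Let $u=\nabla_xf$ and $y(t)=\nu t^3$, so that $1\le y\le t^2$ on $[\nu^{-1/3},t_1]$. We have
\[
(\cD+\kappa E\cdot\nabla_v-\nu L_f)u=-\kappa\nabla_xE\cdot\nabla_vf .
\]
By Lemma \ref{l:short} and the rapid decay of $E$, for every $q$ and $t'\ge\nu^{-1/3}$,
\begin{equation}\label{restart}
\|u\|_{X_5([t',t_1])}\ls\|u(t')\|_{H_5}+y(t')^{-q}.
\end{equation}
Suppose that $\|u\|_{H_5}\ls y^{-p}$ on $[\nu^{-1/3},t_1]$. This is true for $p=0$. Interpolation with \eqref{sob} gives $\|u\|_{H^1_0}\ls y^{-p+1/4}$. Let $t\ge2\nu^{-1/3}$. By \eqref{restart}, there is $t'\in[t/2,t]$ with $\|u(t')\|_{D_5}\ls(\nu t)^{-1/2}y(t)^{-p}$. Since $u$ has no zero mode and $t'\nabla_x=(\nabla_v+t'\nabla_x)-\nabla_v$,
\[
\|u(t')\|_{H_0}\le\|\nabla_xu(t')\|_{H_0}\ls t^{-1}\big(\|u(t')\|_{H^1_0}+\|u(t')\|_{D_5}\big)\ls y(t)^{-p-1/4}.
\]
Interpolating again and using \eqref{restart}, we get $\|u(t)\|_{H_5}\ls y(t)^{-p-1/8}$. For $t\le2\nu^{-1/3}$ this bound is trivial. By induction, $\|u\|_{H_5}$ decays faster than any given power of $y$. One more interpolation gives the bound for $\|f_{\neq}\|_{H^n_m}$. The bound for $f_0$ is part of \eqref{sob}.
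\end{proof}

\begin{proof}[Proof of Proposition \ref{p2}]
The system conserves the mass, the momentum and the energy $\iint|v|^2f+\kappa\|E\|_{L^2}^2$. By Proposition \ref{p1} at $t=t_1$, these quantities equal $\mathsf m[F_{\rm in}]+o(1)$. Choose $(\theta,\theta',v_0)=(1,1,0)+o(1)$ in \eqref{tilde} so that they equal $\mathsf m[\widetilde F]$. Then $h=f-\widetilde F(\nu t)$ satisfies $h_{\neq}=f_{\neq}$ and
\begin{equation}\label{mom}
\mathsf m[h_0]=\big(0,0,-\kappa\|E\|_{L^2}^2\big).
\end{equation}
On $[t_1,T]$ define
\[
\cE_1=\|f_{\neq}\|_{X^r_7},\qquad\cE_2=\sum_{j=0}^r\|h\|_{X^j_{m_j}},\qquad m_j=10+2(r-j).
\]
Proposition \ref{p1} gives $\|f_{\neq}(t_1)\|_{H^r_7}\ls\nu^{6r+8}$ and $\|h(t_1)\|_{H^r_{m_0}}=o(1)$. We assume
\begin{equation}\label{H3}
\cE_1\le\nu^{4r+6},\qquad\cE_2\le\ve_2,
\end{equation}
where $\ve_2\le1$ is small and fixed. For small $\ve_2$ and $\ve$, Lemma \ref{l:long}(ii) applies with $g=f_0$. Note that
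\begin{equation}\label{Eb}
\big\|\,\|E\|_r\big\|_{L^2_t}\ls\nu^{-1/2}\cE_1,\qquad\|E\|_{L^\infty}\ls\la t\ra^{-2}\cE_1 .
\end{equation}
By \eqref{Q3}, \eqref{Eb} and interpolation between the weights $7$ and $10$,
\begin{equation}\label{N}
\|\mathcal N\|_{Y^r_7}\ls\cE_1^2+\nu^{-1}\cE_1\|f_{\neq}\|_{L^\infty H^r_{17/2}}\ls\nu^{-1}\cE_1^{3/2}.
\end{equation}
Since $\|h\|_{H^r_5}\ls\|h\|_{D^r_7}$, \eqref{Q3} also gives $\|\nu Q(h,h)\|_{Y^j_{m_j}}\ls\cE_2^2$ for $j\le r$. The same holds with $h_0$ in place of $h$.

\smallskip\noindent\textbf{Step 1. The non-zero modes.}
Apply $\Gamma^\alpha$ to \eqref{nonzero}, with $|\alpha|=j\le r$. The commutators are
\[
\nu L_{\Gamma^\beta f_0}\Gamma^{\alpha-\beta}f_{\neq}\quad\text{and}\quad\kappa\Gamma^{\alpha-\beta}E\cdot\nabla_v\Gamma^\beta f_0,\qquad\beta\ne0 .
\]
We have $\rho[\Gamma^\beta f_0]=0$, $\|f_0\|_{H^r_{10}}\ls1$ and $\|f_0\|_{D^r_7}\ls1+\|h\|_{D^r_7}$. So by \eqref{Q1} the commutators are $O(\nu^{-1}\|f_{\neq}\|_{X^{j-1}_7})$ in $Y_7$. Lemma \ref{l:long}(ii), induction on $j$, \eqref{N} and \eqref{H3} yield
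\[
\cE_1\ls\nu^{-2r-1}\big(\nu^{6r+8}+\nu^{-1}\cE_1^{3/2}\big)\ls\nu^{4r+7}.
\]

\smallskip\noindent\textbf{Step 2. The zero mode.}
By \eqref{zero}, $\partial_th_0=\nu L_{\widetilde F}h_0+\nu Q(h_0,h_0)+\mathcal N_0$. Lemma \ref{l:zero}, \eqref{mom}, \eqref{Eb}, \eqref{N} and Step 1 give
\[
\|h\|_{X_7}\ls o(1)+\cE_2^2 .
\]

\smallskip\noindent\textbf{Step 3. Higher weights.}
Apply $\Gamma^\alpha$, with $|\alpha|\le j\le r$, to
\begin{equation}\label{h}
(\cD-\nu L_{\widetilde F})h=\nu Q(h,h)-\kappa E\cdot\nabla_v(h+\widetilde F).
\end{equation}
Test against $u=\Gamma^\alpha h$ in $H_{m_j}$ and use \eqref{L1}. The local term $\nu^{1/2}\|u\|_{L^2H_0}$ is bounded by $C\|h\|_{X_7}$ if $\alpha=0$. If $\alpha\ne0$, it is bounded by $C(\cE_1+\|h\|_{X^{j-1}_7})$, because $\Gamma$ acts on zero modes as $(0,\nabla_v)$. By \eqref{L2}, the commutators with $\nu L_{\widetilde F}$ are $O(\|h\|_{X^{j-1}_{m_j}})$ in $Y_{m_j}$. For the field term we integrate $E\cdot\nabla_vu$ by parts and use $m_{j-1}=m_j+2$:
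\begin{multline*}
\big|\la\Gamma^\alpha(E\cdot\nabla_v(h+\widetilde F)),u\ra_{m_j}\big|\\
\ls\|E\|_{L^\infty}\|u\|_{H_{m_j}}^2+\|E\|_r\big(\|h\|_{D^{j-1}_{m_{j-1}}}\|u\|_{H_{m_j}}+\|u\|_{D_{m_j}}\big).
\end{multline*}
By \eqref{Eb}, its time integral is $O(\nu^{-1}\cE_1)=o(1)$. Terms of order $j-1$ are absent for $j=0$. With Step 2, we arrive at
\[
\|h\|_{X^j_{m_j}}\ls o(1)+\cE_2^2+\|h\|_{X^{j-1}_{m_{j-1}}}.
\]
By induction, $\cE_2\le o(1)+C\cE_2^2$. If $\ve_2$ is small enough, then $\cE_2=o(1)$.

Both bounds in \eqref{H3} are thus improved for small $\ve$. By Lemma \ref{l:loc} the solution is global, and the bounds hold with $T=\infty$. They imply the stated estimates. They also show that $\|h\|_{H_7}^2\ls\|h\|_{D_{m_0}}^2$ is integrable in time. By \eqref{h}, \eqref{L1}, \eqref{Q3} and the smallness of $\cE_2$, the derivative of $\|h\|_{H_7}^2$ is bounded above. Hence $\|h(t)\|_{H_7}\to0$, and $f(t)$ converges to the Maxwellian $\widetilde F(\infty)$.
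\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(i) Take $\kappa_*=0$, $f^*=g(x-tv,v)$ and $\mathcal B=\{g\}$. The density $\rho[f^*]$ is positive and continuous, and it converges uniformly to a positive constant. So \eqref{damped} holds, and \eqref{P} is trivial.

(ii) The stationary solution $g$ is damped. The solution $F(\tau)$ is radial by uniqueness and positive by the strong maximum principle. Such profiles are Penrose stable, cf.\ \cite{MV}. Indeed, for ${\rm Re}\,z>0$,
\[
\int_0^\infty e^{-zt}\,t\,\widehat F(\tau,kt)\,dt=\int_{\R^3}\frac{F(\tau,v)\,dv}{(z+ik\cdot v)^2}=2\pi\int_\R\frac{y^2F(\tau,|y|)}{z^2+|k|^2y^2}\,dy .
\]
This is positive for real $z\ge0$. It has nonzero imaginary part if ${\rm Re}\,z>0$ and ${\rm Im}\,z\neq0$. At $z=i\omega\ne0$, Plemelj's formula shows that the imaginary part is a nonzero multiple of $F(\tau,|\omega|/|k|)>0$. Hence \eqref{P} holds for every $\kappa_*>0$.
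\end{proof}

\end{document}
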